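\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dD}{{\partial\mathbb{D}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ol}{\overline}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ze}{\zeta}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Szeg\H o--Kolmogorov Theorem for Lyapunov Exponents]
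{A Szeg\H o--Kolmogorov Theorem for Lyapunov Exponents of Ergodic CMV,
Jacobi, and Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Kotani's theorem, the Lyapunov exponent of a nondeterministic ergodic
operator in one dimension is positive almost everywhere. We prove that it
satisfies the Szeg\H o condition. For CMV operators, the error in predicting a
Verblunsky coefficient from its past is at most the geometric mean of twice the
Lyapunov exponent. This inequality is sharp, and integrability of the logarithm
is the exact threshold for determinism. We also obtain the corresponding bounds
for Jacobi operators and for Schr\"odinger operators on $\Z$ and on $\R$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{s1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

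Our purpose is to determine how small the Lyapunov exponent of a
one-dimensional ergodic operator can be if the coefficients of the operator
cannot be predicted from their past.

Let $\D$ be the open unit disk and $dm$ normalized Lebesgue measure on $\dD$. A
stationary ergodic sequence $\al=\{\al_n\}_{n\in\Z}\subset\D$ of Verblunsky
coefficients defines a random unitary CMV operator $U$ on $\ell^2(\Z)$ (see
\cite{CMV03} and \cite[Sect.\ 10.5]{Si05}, whose conventions we use). Its
transfer matrices and Lyapunov exponent are
\begin{align}
&A_n(z)=\frac1{\rho_n}\begin{pmatrix} z&-\ol{\al_n}\\ -\al_nz&1\end{pmatrix},
\quad \rho_n=\big(1-|\al_n|^2\big)^{1/2}, \label{1.1}\\
&\ga(z)=\lim_{n\to\infty}\frac1n\,\E\log\|A_{n-1}(z)\cdots A_0(z)\|,
\quad z\in\C. \label{1.2}
\end{align}
Let $\cF_n$ be the $\sigma$-algebra generated by $\al_{-1},\dots,\al_{-n}$, and
$\cF_\infty$ the one generated by the whole past. The sequence is called
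{\it deterministic} if $\al_0$ is $\cF_\infty$-measurable up to null sets.

Kotani \cite{Ko84} proved, for Schr\"odinger operators on $\R$, that the
potential is deterministic if $\ga$ vanishes on a set of positive Lebesgue
measure. The discrete case is due to Simon \cite{Si83}, the case of Jacobi and
Sturm--Liouville operators to Minami \cite{Mi86}, and the unitary case is
treated in \cite{GT94} and \cite[Sect.\ 10.11]{Si05}. For extensions and
applications we refer to \cite{BRZ09}, \cite{Da07}, \cite{DK05}, \cite{KKS85},
\cite{Ko89}, and \cite{Re11}. These results are qualitative. Quantitative lower
bounds on $\ga$ are known under further assumptions, such as independence, a
Markov structure, specific dynamics, or small or large coupling; see, for
instance, \cite{CS95}, \cite{Kr11}, \cite{PF92}, \cite{SS15}, and \cite{X26}.

In the linear theory much more is known. By the theorem of Szeg\H o and
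Kolmogorov (cf.\ \cite{GS58}), the mean square error of linear prediction for a
stationary sequence with spectral density $w$ equals $\exp\int\log w\,dm$. Hence
linear prediction is perfect as soon as $\log w\notin L^1$, even if $w$ has just
one zero. At weak coupling $2\ga$ is, to leading order, the spectral density of
$\al$ (cf.\ Remark \ref{r2.7}), so Kotani's theorem is the nonlinear version of
only the crudest consequence of this formula. This raises the question of whether
the Szeg\H o condition itself governs the nonlinear problem: {\it Does
$\int\log\ga\,dm=-\infty$ force determinism, and does the geometric mean of
$\ga$ control the prediction error?} We know of no answer in the literature. We
show that the answer to both parts is yes, at arbitrary coupling and with no
mixing assumption.

Kotani's argument passes to boundary values of Weyl--Titchmarsh functions at
points where $\ga=0$, and gives no information where $\ga$ is small but
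positive. We take no boundary values of these functions. Instead, we join the
right Weyl--Titchmarsh function in $\D$ and the left one outside $\ol\D$ into a
single random function, and we compute the covariance of its powers at two
different spectral parameters. The result is the covariance of the Cauchy kernels
in $L^2(\dD;2\ga\,dm)$, and so Szeg\H o's extremal problem applies.

Section \ref{s2} contains this computation and the main inequality for CMV
operators. Jacobi operators are treated in Section \ref{s3}, and Schr\"odinger
operators on $\R$ in Section \ref{s4}. In Section \ref{s5} we construct
nondeterministic sequences whose Lyapunov exponents are as small as the Szeg\H o
condition permits. Appendix \ref{A} states the known results that we use.

We now state the main theorems. For a random variable $Y$ and a $\sigma$-algebra
$\cF$ we write $e(Y|\cF)=\E|Y-\E[Y|\cF]|^2$, and we define the
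{\it prediction errors} of $\al$ by
\begin{equation}\label{1.3}
\ve_n=\sum_{k=1}^\infty\frac1k\,e\big(\al_0^k\big|\cF_n\big)
\ \geq\ e(\al_0|\cF_n),\quad n\in\N\cup\{\infty\}.
\end{equation}
Thus $\al$ is deterministic if and only if $\ve_\infty=0$. If $\al_0'$ is a
conditionally independent copy of $\al_0$ given $\cF_n$, then summing the series
gives the M\"obius invariant expression
\[
\ve_n=\frac12\,\E\log\bigg(1+\frac{|\al_0-\al_0'|^2}
{(1-|\al_0|^2)(1-|\al_0'|^2)}\bigg).
\]

\begin{theorem}\label{t1.1}
Let $\al$ be stationary and ergodic with $\E\log(1/\rho_0)<\infty$. For every
polynomial $P$ of degree at most $n$ with $P(0)=1$,
\begin{equation}\label{1.4}
\ve_n\leq\int_\dD|P|^2\,2\ga\,dm.
\end{equation}
Moreover,
\begin{equation}\label{1.5}
\ve_\infty\leq\exp\bigg(\int_\dD\log(2\ga)\,dm\bigg).
\end{equation}
In particular, $\log\ga\in L^1(\dD)$ whenever $\al$ is nondeterministic. Equality
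holds in \eqref{1.5} if the $\al_n$ are independent with a rotation invariant law.
\end{theorem}

\begin{theorem}\label{t1.2}
Let $V$ be a bounded, real, stationary ergodic potential, and let $\ga$ be the
Lyapunov exponent of the associated Schr\"odinger operator $H$.\\
$(i)$ Suppose $(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n$ on $\ell^2(\Z)$, and that almost
surely $\sigma(H)\subseteq[c-2\cosh\kappa,c+2\cosh\kappa]$, $\kappa\geq0$. Then
\begin{equation}\label{1.6}
e(V_0|V_{-1},V_{-2},\dots)\leq 2e^{2\kappa}\exp\bigg(\frac1\pi\int_0^\pi
\log\ga(c+2\cosh\kappa\cos\theta)\,d\theta\bigg).
\end{equation}
In particular, $\log\ga\in L^1_{\rm loc}(\R)$ if $V$ is nondeterministic.\\
$(ii)$ Suppose $H=-d^2/dx^2+V$ on $L^2(\R)$ and $E_0<\operatorname{ess\,inf}V$.
If $V|_{(0,\infty)}$ is not a measurable function of $V|_{(-\infty,0)}$, then
\begin{equation}\label{1.7}
\int_\R\frac{\log\ga(E_0+t^2)}{1+t^2}\,dt>-\infty.
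\end{equation}
\end{theorem}

For example, a single zero at which $\ga(E)=O(e^{-b/|E-E_1|})$, $b>0$, forces
determinism. On $\R$, so does the decay $\ga(E)=O(e^{-b\sqrt E})$ as
$E\to\infty$.

Since deterministic operators can have positive Lyapunov exponent, there is no
converse for an individual sequence. The next theorem provides the converse at
the level of the size of $\ga$. We prove it for CMV operators only.

\begin{theorem}\label{t1.3}
Let $0\leq g\in C^2(\dD)$. The following are equivalent:\\
$(i)$ $\log g\in L^1(\dD)$.\\
$(ii)$ There is a nondeterministic sequence $\al$ as in Theorem \ref{t1.1} such
that $\ga\leq hg$ a.e.\ on $\dD$ for some $0\le h\in L^1(\dD)$.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prediction Theory for Ergodic CMV Operators}\label{s2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section is devoted to Theorem \ref{t1.1}. Scalar products are linear in the
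first argument, and logarithms are principal values. The standing assumption is
the following.

\begin{hypothesis}\label{h2.1}
The sequence $\al=\{\al_n\}_{n\in\Z}\subset\D$ is stationary and ergodic on a
probability space $\Omega$, and $\E\log(1/\rho_0)<\infty$.
\end{hypothesis}

Let $f(\cdot\,;\beta_0,\beta_1,\dots)$ be the Schur function with parameters
$\beta_0,\beta_1,\dots$ (cf.\ \eqref{A.1}), and set
\begin{equation}\label{2.1}
F_n(z)=\begin{cases} f(z;\al_n,\al_{n+1},\dots), & |z|<1,\\
z^{-1}f(z^{-1};-\al_{n-1},-\al_{n-2},\dots), & |z|>1.\end{cases}
\end{equation}
Then $|F_n(z)|<1$ and $|zF_n(z)|<1$ on $\C\backslash\dD$. Up to the convention
for $\al$, the function $zF_n(z)$ is the right Weyl--Titchmarsh function $\Phi_+$
of Gesztesy and Zinchenko \cite[Sect.\ 2]{GZ06} in $\D$, and their left function
$\Phi_-$ outside $\ol\D$. Equation \eqref{2.2} below is the Riccati equation
that they derive for both.

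\begin{lemma}\label{l2.2}
Let $z\in\C\backslash\dD$. Then
\begin{equation}\label{2.2}
F_n(z)=\frac{\al_n+zF_{n+1}(z)}{1+\ol{\al_n}zF_{n+1}(z)},\quad n\in\Z,
\end{equation}
and $\log(1-|F_0(z)|^2)$, $\log(1-|zF_1(z)|^2)$, and
$\log(1+\ol{\al_0}zF_1(z))$ are integrable.
\end{lemma}

\begin{proof}
For $|z|<1$, \eqref{2.2} is \eqref{A.1}. For $|z|>1$, \eqref{A.1} gives
$zF_{n+1}=(F_n-\al_n)/(1-\ol{\al_n}F_n)$, which is equivalent to \eqref{2.2}.
From \eqref{2.2} one computes, for $z,w\in\C\backslash\dD$,
\begin{equation}\label{2.3}
1-F_0(z)\ol{F_0(w)}=\frac{\rho_0^2\big(1-z\ol wF_1(z)\ol{F_1(w)}\big)}
{\big(1+\ol{\al_0}zF_1(z)\big)\ol{\big(1+\ol{\al_0}wF_1(w)\big)}}.
\end{equation}
The number $1+\ol{\al_0}zF_1(z)$ has positive real part and modulus between
$\rho_0^2/2$ and $2$, so its logarithm is integrable. If $|z|<1$ then
$|zF_1(z)|\leq|z|$, and if $|z|>1$ then $|F_0(z)|\leq1/|z|$. Hence one of the
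first two logarithms is bounded, and the other is integrable by \eqref{2.3} with
$w=z$.
\end{proof}

We may therefore define
\begin{equation}\label{2.4}
\Gamma(z)=\E\log\frac{1+\ol{\al_0}zF_1(z)}{\rho_0},\quad z\in\C\backslash\dD.
\end{equation}
This function is analytic in $\D$, and $\Gamma(0)$ is real. The case $z=w\in\D$
of the next lemma is a familiar formula of Kotani theory (cf.\ \cite{GT94},
\cite[Sect.\ 10.11]{Si05}). What matters for us is that it holds off the
diagonal, also when $z$ and $w$ lie on opposite sides of $\dD$.

\begin{lemma}\label{l2.3}
For all $z,w\in\C\backslash\dD$,
\begin{equation}\label{2.5}
\sum_{k=1}^\infty\frac{1-(z\ol w)^k}{k}\,
\E\Big[F_0(z)^k\,\ol{F_0(w)}^{\,k}\Big]=\Gamma(z)+\ol{\Gamma(w)}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{2.3} may be viewed as functions of
$(\al_0,zF_1(z),wF_1(w))\in\D^3$. All factors have positive real part there and
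equal $1$ at the origin. Hence we may take logarithms factor by factor. Taking
expectations and using stationarity,
\[
\E\log\big(1-z\ol wF_0(z)\ol{F_0(w)}\big)-\E\log\big(1-F_0(z)\ol{F_0(w)}\big)
=\Gamma(z)+\ol{\Gamma(w)}.
\]
Now expand both logarithms. The series may be integrated termwise by Lemma
\ref{l2.2}, since $2\sum_k|xy|^k/k\leq-\log(1-|x|^2)-\log(1-|y|^2)$ for
$x,y\in\D$.
\end{proof}

\begin{lemma}\label{l2.4}
For all $z\in\C\backslash\dD$,
\begin{equation}\label{2.6}
\Gamma(z)=\int_\dD\frac{\ze+z}{\ze-z}\,\ga(\ze)\,dm(\ze).
\end{equation}
\end{lemma}

\begin{proof}
Let $0<|z|<1$. Taking $w=z$ in \eqref{2.5} gives $\Re\Gamma(z)\geq0$. By
\eqref{2.2},
\begin{equation}\label{2.7}
A_n(z)\binom1{zF_n(z)}=\frac{z\rho_n}{1+\ol{\al_n}zF_{n+1}(z)}
\binom1{zF_{n+1}(z)}.
\end{equation}
By the ergodic theorem, the solution with initial value $(1,zF_0(z))^\top$ has
exponential growth rate $\log|z|-\Re\Gamma(z)$. Since $\det A_n(z)=z$, the two
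Oseledets exponents are $\ga(z)\geq\frac12\log|z|$ and $\log|z|-\ga(z)$. The rate
just found is at most $\log|z|<\frac12\log|z|$, so it is the second exponent.
Thus $\Re\Gamma(z)=\ga(z)$.

By Theorem \ref{tA.2}, $\ga|_\D$ is the Poisson integral of $\ga|_\dD$. Since
$\Gamma(0)$ is real, \eqref{2.6} holds in $\D$. Finally, \eqref{2.5} with
$w=1/\ol z$ gives $\Gamma(1/\ol z)=-\ol{\Gamma(z)}$, and the right-hand side of
\eqref{2.6} has the same symmetry.
\end{proof}

Next, let $\cH=L^2(\Omega;\ell^2(\Lambda))$, where
$\Lambda=\{(j,k)\in\Z^2\,|\,0\leq j<k\}$, and introduce
\begin{equation}\label{2.8}
X(z)=\big\{k^{-1/2}z^jF_0(z)^k\big\}_{(j,k)\in\Lambda},\qquad
K_z(\ze)=\frac1{\ze-z},\quad z\in\C\backslash\dD.
\end{equation}

\begin{theorem}\label{t2.5}
Assume Hypothesis \ref{h2.1}. Then $X(z)\in\cH$, and
\begin{equation}\label{2.9}
(X(z),X(w))_\cH=\int_\dD K_z\,\ol{K_w}\,2\ga\,dm,\quad
z,w\in\C\backslash\dD,\ z\ol w\neq1.
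\end{equation}
\end{theorem}

\begin{proof}
Divide \eqref{2.5} by $1-z\ol w$ and use
$(1-(z\ol w)^k)/(1-z\ol w)=\sum_{j<k}(z\ol w)^j$. For $w=z$ this shows that
$X(z)\in\cH$, and in general it shows that
\[
(X(z),X(w))_\cH=\frac{\Gamma(z)+\ol{\Gamma(w)}}{1-z\ol w}.
\]
It remains to insert \eqref{2.6} and to note that, for $\ze\in\dD$,
\[
\frac{\ze+z}{\ze-z}+\ol{\bigg(\frac{\ze+w}{\ze-w}\bigg)}
=2(1-z\ol w)K_z(\ze)\ol{K_w(\ze)}. \qedhere
\]
\end{proof}

Identity \eqref{2.9} takes the place of Kolmogorov's isomorphism in linear
prediction theory.

\begin{proof}[Proof of Theorem \ref{t1.1}]
By \eqref{2.9}, the assignment $K_z\mapsto X(z)$, for $z=0$ and $|z|>1$, extends
to a linear isometry $\mathcal W$ from the closed span of these $K_z$ in
$L^2(\dD;2\ga\,dm)$ into $\cH$. For $l\in\N$, Cauchy's formula reads
\[
\ze^{l-1}=-\frac1{2\pi i}\oint_{|w|=2}w^{l-1}K_w(\ze)\,dw,
\]
and the Riemann sums converge uniformly in $\ze\in\dD$. Thus $\ze^{l-1}$ belongs
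to the domain of $\mathcal W$, and
\[
\mathcal W\ze^{l-1}=-\frac1{2\pi i}\oint_{|w|=2}w^{l-1}X(w)\,dw.
\]
The $(j,k)$-component of this vector is the coefficient of $w^{-l}$ in
\[
-k^{-1/2}w^{j-k}f(w^{-1};-\al_{-1},-\al_{-2},\dots)^k.
\]
Since $k-j\geq1$, it involves only Taylor coefficients of $f$ of order at most
$l-1$. Hence $\mathcal W\ze^{l-1}$ is $\cF_l$-measurable.

Now let $P(\ze)=1+c_1\ze+\dots+c_n\ze^n$. Then
$\ze^{-1}P=K_0+\sum_{l=1}^nc_l\ze^{l-1}$, and so $\mathcal W(\ze^{-1}P)=X(0)+Y$
with $Y$ measurable with respect to $\cF_n$. The components of $X(0)$ are
$k^{-1/2}\al_0^k$ for $j=0$ and zero for $j>0$. Therefore,
\[
\ve_n=\big\|X(0)-\E[X(0)|\cF_n]\big\|_\cH^2\leq\|X(0)+Y\|_\cH^2
=\int_\dD|P|^2\,2\ga\,dm,
\]
which is \eqref{1.4}. Since $\ve_\infty\leq\ve_n$, Szeg\H o's theorem \eqref{A.2}
yields \eqref{1.5}. As $\ga$ is bounded on $\dD$, $\ve_\infty>0$ implies
$\log\ga\in L^1(\dD)$.

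If the $\al_n$ are independent and rotation invariant, then
$\E[\al_0^k|\cF_\infty]=0$ for all $k\in\N$, and hence
\[
\ve_\infty=-\E\log\big(1-|\al_0|^2\big)=2\Gamma(0)=\int_\dD2\ga\,dm.
\]
By Jensen's inequality this is at least the right-hand side of \eqref{1.5}, so
equality holds.
\end{proof}

\begin{corollary}\label{c2.6}
Assume Hypothesis \ref{h2.1} and let $\al$ be nondeterministic. Then
\[
m(\{\ze\in\dD\,|\,2\ga(\ze)<\delta\})\leq
\frac{\log(1/\ve_\infty)+2\,\E\log(1/\rho_0)}{\log(1/\delta)},\quad 0<\delta<1.
\]
\end{corollary}

\begin{proof}
By \eqref{1.5}, $\int\log^-(2\ga)\,dm\leq\log(1/\ve_\infty)+\int2\ga\,dm$. Apply
Chebyshev's inequality.
\end{proof}

\begin{remark}\label{r2.7}
Let $\al=\lambda\xi$ with $\xi$ bounded, and let $\lambda\downarrow0$. By
\eqref{2.2} and \eqref{2.4},
\[
\Gamma(z)=\lambda^2\bigg(\frac12\E|\xi_0|^2
+\sum_{k=1}^\infty\E\big[\ol{\xi_0}\xi_k\big]z^k\bigg)+O(\lambda^4)
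\]
locally uniformly in $\D$. Thus $2\lambda^{-2}\ga\,dm$ converges weakly to the
spectral measure of $\xi$. After division by $\lambda^2$, the right-hand side of
\eqref{1.4} tends to the linear prediction error
$\E|\xi_0+c_1\xi_{-1}+\dots+c_n\xi_{-n}|^2$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prediction Theory for Ergodic Jacobi Operators}\label{s3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We next transfer \eqref{1.5} to the Jacobi operator
$(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1}$ on $\ell^2(\Z)$. The tool is a version
of the Geronimus relations that respects the past.

\begin{hypothesis}\label{h3.1}
The real sequence $\{(a_n,b_n)\}_{n\in\Z}$ is stationary and ergodic. Almost
surely, $a_n\geq a$ for some constant $a>0$, and $\|J\|\leq2$.
\end{hypothesis}

The last condition is only a normalization for bounded coefficients. We denote the
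Lyapunov exponent of $J$ by $L$. We let $\cG$ be the $\sigma$-algebra generated by
$(a_n,b_n)$, $n\leq-1$, and $\cG'$ the one generated by $\cG$ and $b_0$.

\begin{theorem}\label{t3.2}
Assume Hypothesis \ref{h3.1}. Then $a\leq1$, and
\begin{equation}\label{3.1}
e(b_0|\cG)+e(a_0^2|\cG')\leq2\Big(1+\sqrt{1-a^2}\Big)^2
\exp\bigg(\frac1\pi\int_0^\pi\log L(2\cos\theta)\,d\theta\bigg).
\end{equation}
In particular, the integral is finite unless $(a_0,b_0)$ is $\cG$-measurable.
\end{theorem}

\begin{proof}
We may assume $\|J\|<2$. Indeed, the operator $sJ$, $0<s<1$, has Lyapunov
exponent $L(\cdot/s)$. Since $L$ is upper semicontinuous and locally bounded,
Fatou's lemma allows us to let $s\uparrow1$ in \eqref{3.1}.

Let $J_n$ be the restriction of $J$ to $\ell^2((-\infty,n]\cap\Z)$, and define
positive numbers $x_n$, $y_n$ by
\[
1/x_n=((2-J_n)^{-1}\delta_n,\delta_n),\qquad
1/y_n=((2+J_n)^{-1}\delta_n,\delta_n).
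\]
Taking Schur complements gives
\begin{equation}\label{3.2}
x_n=2-b_n-a_{n-1}^2/x_{n-1},\qquad y_n=2+b_n-a_{n-1}^2/y_{n-1}.
\end{equation}
In particular $0<x_n+y_n<4$, so there are unique $\al_j\in(-1,1)$ with
\[
x_n=(1-\al_{2n-1})(1-\al_{2n}),\qquad y_n=(1-\al_{2n-1})(1+\al_{2n}).
\]
The sum and the difference of the two equations \eqref{3.2} yield, for all
$n\in\Z$,
\begin{align}
\begin{split}\label{3.3}
a_n^2&=(1-\al_{2n-1})(1-\al_{2n}^2)(1+\al_{2n+1}),\\
b_n&=(1-\al_{2n-1})\al_{2n}-(1+\al_{2n-1})\al_{2n-2}.
\end{split}
\end{align}
Since $a_n\geq a$, the $\al_j$ stay uniformly away from $\pm1$. By \eqref{3.2} and
\eqref{3.3}, the variables $\al_j$, $j\leq-1$, generate $\cG$, and the variables
$\al_j$, $j\leq0$, generate $\cG'$.

Put $\ell_n=1-\al_{2n-1}=(x_n+y_n)/2$. From \eqref{3.2} and
$1/x+1/y\geq4/(x+y)$ we get $\ell_n\leq2-a^2/\ell_{n-1}$. The essential supremum
$\ell$ of $\ell_0$ thus satisfies $\ell^2-2\ell+a^2\leq0$, so $a\le 1$ and
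$\ell\leq1+\sqrt{1-a^2}$. By \eqref{3.3},
\begin{equation}\label{3.4}
e(b_0|\cG)+e(a_0^2|\cG')\leq\ell^2\big[e(\al_0|\cG)+e(\al_1|\cG')\big].
\end{equation}

Let $\tau$ be independent of $J$ and uniform on $\{0,1\}$. The sequence
$\{\al_{j+\tau}\}_{j\in\Z}$ is a factor of the tower of height two over an ergodic
system, so it satisfies Hypothesis \ref{h2.1}. Let $\ga$ be its Lyapunov
exponent. Conditioning on $\tau$ as well can only decrease the prediction error,
and hence \eqref{1.5} gives
\begin{equation}\label{3.5}
\frac12\big[e(\al_0|\cG)+e(\al_1|\cG')\big]\leq
\exp\bigg(\int_\dD\log(2\ga)\,dm\bigg).
\end{equation}

It remains to show that $2\ga(e^{i\theta})=L(2\cos\theta)$ a.e. Fix $0<|z|<1$ and
let $(\varphi_n,\varphi_n^*)^\top=A_{n-1}(z)\cdots A_0(z)(1,1)^\top$. The vector
$(1,1)^\top$ is not parallel to the slow Oseledets direction $(1,zF_0(z))^\top$
found in \eqref{2.7}, and $|\varphi_n|\leq|\varphi_n^*|$. Therefore
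$n^{-1}\log|\varphi_n^*|\to\ga(z)$ almost surely. By Theorem \ref{tA.3} and
\eqref{3.3},
\[
p_n=\frac{z^{-n}(\varphi_{2n}+\varphi_{2n}^*)}{\sqrt{2(1-\al_{2n-1})}}
=\frac{z^{-n}(z\varphi_{2n-1}+\varphi_{2n-1}^*)}{\sqrt{2(1+\al_{2n-1})}}
\]
solves $(Jp)_n=(z+1/z)p_n$ for $n\geq2$. Its growth rate is $2\ga(z)-\log|z|$.
This is positive, and so it equals $L(z+1/z)$ by Oseledets' theorem. Thus
\[
L(z+1/z)+\log|z|=2\ga(z),\quad 0<|z|<1.
\]
By Theorem \ref{tA.2}, the two sides are the Poisson integrals of
$L(2\cos\theta)$ and $2\ga(e^{i\theta})$, respectively. These functions therefore
agree a.e., and \eqref{3.1} follows from \eqref{3.4} and \eqref{3.5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}\,$(i)$]
Apply Theorem \ref{t3.2} to $J=(H-c)/\cosh\kappa$. Here $a=1/\cosh\kappa$ and
$b_0=a(V_0-c)$, and $(1+\sqrt{1-a^2})/a=e^\kappa$. Since $\kappa$ may be taken
arbitrarily large and $\ga$ is locally bounded, the last assertion follows.
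\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prediction Theory for Ergodic Schr\"odinger Operators on $\R$}
\label{s4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we repeat the argument of Section \ref{s2} with the half-planes $\C_\pm$ in
place of the two components of $\C\backslash\dD$. Subtracting $E_0$ from $V$, we
may work under the following assumption.

\begin{hypothesis}\label{h4.1}
$V$ is a jointly measurable, bounded, stationary ergodic process on $\R$, and
$V\geq v$ for some constant $v>0$.
\end{hypothesis}

Let $\cF_-$ be the $\sigma$-algebra generated by $V|_{(-\infty,0)}$. Let
$\psi_\pm(x,z)$ be the Weyl--Titchmarsh solutions and $m_\pm=\psi_\pm'/\psi_\pm$
(cf.\ Theorem \ref{tA.4}). The real, bounded, stationary function
$r(x)=m_-(x,0)$ satisfies the Miura relation $V=r'+r^2$. For $k\in\C_\pm$ we set
\begin{equation}\label{4.1}
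W(x,k)=\frac{m_\pm(x,k^2)-r(x)}{k},\qquad F(x,k)=\frac{W(x,k)-i}{W(x,k)+i}.
\end{equation}
Note that $r(0)$ and $F(0,k)$, $k\in\C_-$, are $\cF_-$-measurable.

\begin{lemma}\label{l4.2}
For each $k\in\C\backslash\R$ there is a constant $q<1$ with $|F(x,k)|\leq q$ for
all $x$, almost surely. Moreover,
\begin{equation}\label{4.2}
F'=-2ikF-r(1-F^2).
\end{equation}
\end{lemma}

\begin{proof}
For $k\in\C_\pm$ let $\psi=\psi_\pm(\cdot,k^2)$ and $\chi=W\psi$. Then
$\psi'=r\psi+k\chi$ and $\chi'=-k\psi-r\chi$. Hence
$(\Im(\chi\ol\psi))'=-\Im(k)(|\psi|^2+|\chi|^2)$, and so
\[
|\psi(x)|^2\Im W(x,k)=|\Im k|\,\bigg|\int_x^{\pm\infty}
\big(|\psi|^2+|\chi|^2\big)\,dy\bigg|.
\]
Since $\psi'/\psi$ is bounded, $|\psi(y)|\geq|\psi(x)|e^{-C|x-y|}$. Thus $W$ is
bounded and $\Im W$ is bounded below by a positive constant, which gives the first
claim. Finally, $W'=-k(1+W^2)-2rW$, which is equivalent to \eqref{4.2}.
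\end{proof}

\begin{theorem}\label{t4.3}
Assume Hypothesis \ref{h4.1}. For $k,l\in\C\backslash\R$ with $k\neq\ol l$,
\begin{equation}\label{4.3}
\sum_{j=1}^\infty\E\Big[F(0,k)^j\,\ol{F(0,l)}^{\,j}\Big]
=\frac1{2\pi}\int_\R\frac{\ga(t^2)\,dt}{(t-k)(t-\ol l)}.
\end{equation}
\end{theorem}

\begin{proof}
Write $F=F(\cdot,k)$ and $G=\ol{F(\cdot,l)}$. By \eqref{4.2},
\[
(\log(1-FG))'=2i(k-\ol l)\frac{FG}{1-FG}+r(F+G).
\]
The left-hand side is the bounded derivative of a bounded stationary process, so
its mean is zero. With $\Gamma(k)=\E[r(0)F(0,k)]$ we obtain, for all
$k,l\in\C\backslash\R$,
\begin{equation}\label{4.4}
-2i(k-\ol l)\sum_{j=1}^\infty\E\Big[F(0,k)^j\,\ol{F(0,l)}^{\,j}\Big]
=\Gamma(k)+\ol{\Gamma(l)}.
\end{equation}
In particular, $\Gamma(\ol k)=-\ol{\Gamma(k)}$.

For $k\in\C_+$, \eqref{4.1} and \eqref{4.2} also give
$(\log(1-F))'=m_+(\cdot,k^2)-ik+rF$. Taking means and using Theorem \ref{tA.4},
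\[
\Re\Gamma(k)=\ga(k^2)-\Im k,\quad k\in\C_+.
\]
Now $\Gamma$ is bounded and analytic in $\C_+$. By Theorem \ref{tA.4}, the
nontangential boundary values of $\Re\Gamma$ are $\ga(t^2)$ for a.e.\ $t$. Hence,
for some $c\in\R$,
\[
\Gamma(k)=ic+\frac1{\pi i}\int_\R\bigg(\frac1{t-k}-\frac t{1+t^2}\bigg)
\ga(t^2)\,dt.
\]
By symmetry this holds in $\C_-$ too. Inserting it into \eqref{4.4} proves
\eqref{4.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}\,$(ii)$]
Fix $k\in\C_+$. By \eqref{4.3}, the map
$(t-l)^{-1}\mapsto\{F(0,l)^j\}_{j\in\N}$, defined for $l=k$ and for
$l\in\C_-\backslash\{\ol k\}$, extends to an isometry from a subspace of
$L^2(\R;\ga(t^2)\,dt/2\pi)$ into $L^2(\Omega;\ell^2(\N))$. The images of the
kernels with $l\in\C_-$ are $\cF_-$-measurable. Therefore, by \eqref{A.3},
\begin{equation}\label{4.5}
\sum_{j=1}^\infty e\big(F(0,k)^j\big|\cF_-\big)\leq\frac1{2\Im k}
\exp\bigg(\frac{\Im k}{\pi}\int_\R\frac{\log\ga(t^2)}{|t-k|^2}\,dt\bigg).
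\end{equation}
The function $\ga(t^2)$ is essentially bounded, since $\Gamma$ is bounded. Thus,
if \eqref{1.7} fails, the right-hand side of \eqref{4.5} vanishes for every
$k\in\C_+$. Then $F(0,k)$, and with it $m_+(0,k^2)$, is $\cF_-$-measurable for all
$k\in\C_+$. By Theorem \ref{tA.4}, so is $V|_{(0,\infty)}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Optimality of the Szeg\H o Condition}\label{s5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to Theorem \ref{t1.3}. If $(ii)$ holds, then $\log g\geq\log\ga-h$, and
$(i)$ follows from Theorem \ref{t1.1}. For the converse we choose the spectral
data of finite CMV matrices at random and use the Jacobian of Killip and Nenciu
\cite{KN04}. The same coordinates appear in the study of generalized Gibbs
ensembles of the Ablowitz--Ladik lattice \cite{Sp22}.

Assume $(i)$, and note that $\sum_k|k||\hat g(k)|<\infty$. Multiplying $g$ by a
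small constant, we may assume that $g\leq1$ and that
$u(\ze)=1-2\sum_{k\in\Z}|k|\hat g(k)\ze^k$ takes values in $[1/2,3/2]$. Then
$d\nu=u\,dm$ is a probability measure. Comparing Fourier coefficients,
\begin{equation}\label{5.1}
g(\ze)=g_0+\int_\dD\log|\ze-\xi|\,d\nu(\xi),\qquad g_0=\int_\dD g\,dm.
\end{equation}
In what follows, $C$ and $K$ denote constants that depend only on $g$.

For $N\geq2$, divide $\dD$ into consecutive arcs $I_1,\dots,I_N$ with
$\nu(I_j)=1/N$. Their lengths are comparable to $1/N$. Put
$T_j=1+2N\inf_{I_j}g$. Choose, all independently, $z_j=e^{i\theta_j}$ uniformly in
the middle third of $I_j$ for $j\leq N$, and $t_j$ uniformly in $[-T_j,0]$ for
$j<N$. Set $t_N=0$ and
\[
\mu=\sum_{j=1}^N\mu_j\delta_{z_j},\qquad
\mu_j=\frac{e^{t_j}}{\sum_ie^{t_i}}\geq\frac{e^{-T_j}}N.
\]
Let $\al_0,\dots,\al_{N-2}\in\D$ and $\al_{N-1}\in\dD$ be the Verblunsky
coefficients of $\mu$, and let $\lambda$ be normalized area measure on $\D$.

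\begin{lemma}\label{l5.1}
Almost surely,
\begin{equation}\label{5.2}
\sum_{k=0}^{N-2}\log(1/\rho_k)\leq Ng_0+C\log N.
\end{equation}
The law of $(\al_0,\dots,\al_{N-2})$ has a density with respect to
$\lambda^{\otimes(N-1)}$ that is bounded by $K^N$.
\end{lemma}

\begin{proof}
Let $Q(z)=\prod_j(z-z_j)$. If $i$ and $j$ have cyclic distance $d\geq1$ and
$\xi\in I_i$, then $\big|\log|z_j-z_i|-\log|z_j-\xi|\big|\leq C/d$. Also,
$N\int_{I_j}|\log|z_j-\xi||\,d\nu(\xi)\leq C\log N$. Hence \eqref{5.1} gives
\[
\log|Q'(z_j)|\geq N(g(z_j)-g_0)-C\log N,
\]
and therefore $\mu_j|Q'(z_j)|^2\geq N^{-C}e^{-2Ng_0}$. The monic orthogonal
polynomial $\Phi_{N-1}$ of $\mu$ satisfies $\sum_j\Phi_{N-1}(z_j)/Q'(z_j)=1$ by
Lagrange interpolation. By the Cauchy--Schwarz inequality,
\[
\prod_{k=0}^{N-2}\rho_k^{-2}=\|\Phi_{N-1}\|_{L^2(d\mu)}^{-2}
\leq\sum_{j=1}^N\frac1{\mu_j|Q'(z_j)|^2}\leq N^{C+1}e^{2Ng_0}.
\]
This proves \eqref{5.2}.

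Since $g$ is Lipschitz, $g\leq CT_j/N$ on $I_j$. Using $g\leq1$ and $(i)$,
\[
\sum_{j<N}\log(T_j/N)\geq N\int_\dD\log g\,d\nu-CN\geq-C'N.
\]
The density of $(\theta_1,\dots,\theta_N,t_1,\dots,t_{N-1})$ is thus at most
$(CN)^N\prod_{j<N}T_j^{-1}\leq (C'')^N$. These variables are determined by $\mu$.
The second claim now follows from \eqref{A.6} and \eqref{5.2}, after integrating
out $\al_{N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}, $(i)\Rightarrow(ii)$]
Extend $(\al_0,\dots,\al_{N-2})$ by zeros to a two-sided sequence, and shift it by
an independent amount that is uniform on $\{0,\dots,N-2\}$. Let $\mathbb P$ be a
weak limit point, as $N\to\infty$, of the resulting laws on the compact space
$\ol\D^{\,\Z}$. Then $\mathbb P$ is shift invariant. By \eqref{5.2} and lower
semicontinuity,
\begin{equation}\label{5.3}
\E_{\mathbb P}\log(1/\rho_0)\leq g_0.
\end{equation}

The $N\times N$ CMV matrix of $\mu$ has eigenvalues $z_1,\dots,z_N$. All but
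$O(k)$ diagonal entries of its $k$th power are given by the local function $d_k$
of Theorem \ref{tA.2}, evaluated on shifts of $\al$. Since
$N^{-1}\sum_j\delta_{z_j}\to\nu$, taking normalized traces shows that
$\E_{\mathbb P}\,d_k=\int\ze^k\,d\nu$ for all $k\in\N$.

By \eqref{5.3}, almost every ergodic component $\mathbb P_\omega$ of $\mathbb P$
satisfies Hypothesis \ref{h2.1}. We have just seen that the densities of states of
the components average to $\nu$. Hence, by \eqref{A.4}, \eqref{5.3}, and
\eqref{5.1}, their Lyapunov exponents $\ga_\omega$ have average at most $g$ at
every point of $\dD$. By Tonelli's theorem, $\int(\ga_\omega/g)\,dm<\infty$ for
almost every $\omega$.

It remains to check that almost every component is nondeterministic. Let
$S(\cdot\,|\,\cdot)$ denote relative entropy, and let $S_n$ be the relative
entropy of the $\mathbb P$-law of $n$ consecutive coefficients with respect to
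$\lambda^{\otimes n}$. By Lemma \ref{l5.1}, the law of
$(\al_0,\dots,\al_{N-2})$ has relative entropy at most $N\log K$. Relative entropy
with respect to a product measure is nonnegative and superadditive over disjoint
sets of coordinates. The windows of $n$ consecutive sites in $[0,N-2]$ split into
$n$ families of disjoint windows, so their relative entropies sum to at most
$nN\log K$. By convexity and lower semicontinuity, $S_n\leq n\log K$.

By the chain rule,
\[
S_{n+1}-S_n=\E_{\mathbb P}\,S\big(\mathbb P(\al_0\in\cdot\,|\cF_n)\,\big|\,
\lambda\big).
\]
This is nondecreasing in $n$ by convexity, and hence at most $\log K$. Martingale
convergence, lower semicontinuity, and Fatou's lemma give the same bound for
$\cF_\infty$. Thus $\mathbb P(\al_0\in\cdot\,|\cF_\infty)$ is almost surely
absolutely continuous. By the ergodic theorem, applied backward in time, the
ergodic component is $\cF_\infty$-measurable. Therefore this kernel is also the
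conditional law of $\al_0$ given the past under almost every $\mathbb P_\omega$.
Any such component satisfies $(ii)$, with $h=\ga_\omega/g$.
\end{proof}

\begin{corollary}\label{c5.2}
For every $p>1$ there is a nondeterministic sequence satisfying Hypothesis
\ref{h2.1} for which $\log\ga\notin L^p(\dD)$.
\end{corollary}

\begin{proof}
Take $g(e^{i\theta})=\exp(-|\sin(\theta/2)|^{-1/p})$ in Theorem \ref{t1.3}. Then
$\log(1/\ga)\geq\log(1/g)-\log^+h$, where $\log^+h\in L^p$ and
$0\leq\log(1/g)\notin L^p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Basic Facts on Orthogonal Polynomials and Lyapunov Exponents}
\label{A}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For reference, we collect the known results on which the proofs depend.

There is a unique family of analytic maps
$f(\cdot\,;\beta_0,\beta_1,\dots)\colon\D\to\D$, indexed by sequences
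$\{\beta_k\}_{k\geq0}\subset\D$, such that
\begin{equation}\label{A.1}
f(z;\beta_0,\beta_1,\dots)=\frac{\beta_0+zf(z;\beta_1,\beta_2,\dots)}
{1+\ol{\beta_0}zf(z;\beta_1,\beta_2,\dots)}.
\end{equation}
The Taylor coefficient of order $k$ depends only on $\beta_0,\dots,\beta_k$
\cite[Sect.\ 1.3]{Si05}.

\begin{theorem}[Szeg\H o; see \cite{GS58}, {\cite[Ch.\ 2]{Si05}}]\label{tA.1}
If $0\leq w\in L^1(\dD)$, then
\begin{equation}\label{A.2}
\inf\bigg\{\int_\dD|P|^2w\,dm\,\bigg|\,P\text{ a polynomial},\ P(0)=1\bigg\}
=\exp\bigg(\int_\dD\log w\,dm\bigg).
\end{equation}
\end{theorem}

We also need Krein's half-plane form of this result. If $0\leq w\in L^\infty(\R)$
and $k\in\C_+$, then in $L^2(\R;w\,dt/2\pi)$,
\begin{equation}\label{A.3}
\operatorname{dist}\bigg(\frac1{t-k},\
\operatorname{span}\Big\{\frac1{t-l}\Big\}_{l\in\C_-\backslash\{\ol k\}}
\bigg)^2=\frac1{2\Im k}\exp\bigg(\frac{\Im k}\pi\int_\R
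\frac{\log w(t)}{|t-k|^2}\,dt\bigg).
\end{equation}
It follows from \eqref{A.2} by the substitution $\ze=(t-k)/(t-\ol k)$. Indeed,
$dm$ becomes $\pi^{-1}\Im k\,|t-k|^{-2}dt$, and the functions $(t-k)/(t-l)$ become
multiples of $\ze/(\ze-\ze_l)$, $|\ze_l|>1$. These have the same uniformly closed
span on $\dD$ as $\ze,\ze^2,\dots$

\begin{theorem}[Thouless formulas; {\cite[Sect.\ 10.5]{Si05}}, \cite{CL90},
\cite{Te00}]\label{tA.2}
$(i)$ For $k\in\N$, the diagonal entries of $U^k$ are
$(U^k)_{n,n}=d_k(\{\al_{j+n}\}_{j\in\Z})$, where $d_k$ is continuous on
$\ol\D^{\,\Z}$ and depends on $O(k)$ coordinates near $0$. Under Hypothesis
\ref{h2.1}, the density of states $\nu$ is the probability measure on $\dD$ with
$\int\ze^k\,d\nu=\E\,d_k$, and
\begin{equation}\label{A.4}
\ga(z)=\E\log(1/\rho_0)+\int_\dD\log|z-\xi|\,d\nu(\xi),\quad z\in\C.
\end{equation}
$(ii)$ Under Hypothesis \ref{h3.1}, there is a probability measure $\nu_J$ on
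$[-2,2]$ with
\begin{equation}\label{A.5}
L(z)=-\E\log a_0+\int\log|z-x|\,d\nu_J(x),\quad z\in\C.
\end{equation}
Consequently, in $\D$ the functions $\ga(z)$ and $L(z+1/z)+\log|z|$ are the
Poisson integrals of their restrictions to $\dD$.
\end{theorem}

The last assertion holds because $\log|z-\xi|$, $\xi\in\dD$, has this property,
and because $z(z+1/z-2\cos t)=(z-e^{it})(z-e^{-it})$.

\begin{theorem}[Szeg\H o, Geronimus; see {\cite[Sect.\ 2]{KN04}},
{\cite[Sect.\ 13.1]{Si05}}]\label{tA.3}
Let $\varphi_n$ be the orthonormal polynomials on $\dD$ with real Verblunsky
coefficients $\al_0,\al_1,\dots$, and define $a_n>0$ and $b_n$, $n\geq1$, by
\eqref{3.3}. Then
\[
p_n=[2(1-\al_{2n-1})]^{-1/2}z^{-n}\big(\varphi_{2n}(z)+\varphi_{2n}^*(z)\big)
\]
satisfies $(z+1/z)p_n=a_np_{n+1}+b_np_n+a_{n-1}p_{n-1}$ for $n\geq2$.
\end{theorem}

\begin{theorem}[see \cite{CL90}, \cite{CS83}, \cite{Ko84}, \cite{PF92}]
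\label{tA.4}
Assume Hypothesis \ref{h4.1} and let $z\in\C\backslash[v,\infty)$. The equation
$-\psi''+V\psi=z\psi$ has nonvanishing solutions $\psi_\pm$ that are square
integrable near $\pm\infty$. The functions $m_\pm=\psi_\pm'/\psi_\pm$ are
stationary in $x$, analytic in $z$, and bounded by a constant that depends only on
$z$, $v$, and $\|V\|_\infty$. They satisfy $m_\pm'=V-z-m_\pm^2$, and
$\ga(z)=-\Re\E\,m_+(0,z)$. For real $E$, $\ga(E+i\eta)\to\ga(E)$ as
$\eta\downarrow0$. Finally, $m_\pm(0,\cdot)$ depends only on the restriction of
$V$ to $(0,\pm\infty)$, and by the Borg--Marchenko theorem it determines this
restriction measurably.
\end{theorem}

\begin{theorem}[{\cite[Sects.\ 3, 4]{KN04}}]\label{tA.5}
Probability measures $\sum_{j=1}^N\mu_j\delta_{e^{i\theta_j}}$ with exactly $N$
atoms correspond bijectively to Verblunsky coefficients
$\al_0,\dots,\al_{N-2}\in\D$, $\al_{N-1}=e^{i\phi}$. For any local labeling of the
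atoms, and with $t_j=\log(\mu_j/\mu_N)$,
\begin{equation}\label{A.6}
\prod_{j=1}^Nd\theta_j\prod_{j=1}^{N-1}dt_j
=\frac{d\theta_1\cdots d\theta_N\,d\mu_1\cdots d\mu_{N-1}}{\mu_1\cdots\mu_N}
=2^{N-1}\,d\phi\prod_{k=0}^{N-2}\frac{d^2\al_k}{\rho_k^2}.
\end{equation}
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BRZ09} J.\ Breuer, E.\ Ryckman, and M.\ Zinchenko, {\it Right limits and
reflectionless measures for CMV matrices}, Comm.\ Math.\ Phys.\ {\bf 292}, 1--28
(2009).

\bibitem{CMV03} M.\ J.\ Cantero, L.\ Moral, and L.\ Vel\'azquez, {\it
Five-diagonal matrices and zeros of orthogonal polynomials on the unit circle},
Linear Algebra Appl.\ {\bf 362}, 29--56 (2003).

\bibitem{CL90} R.\ Carmona and J.\ Lacroix, {\it Spectral Theory of Random
Schr\"odinger Operators}, Birkh\"auser, Boston, 1990.

\bibitem{CS95} V.\ Chulaevsky and T.\ Spencer, {\it Positive Lyapunov exponents
for a class of deterministic potentials}, Comm.\ Math.\ Phys.\ {\bf 168},
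455--466 (1995).

\bibitem{CS83} W.\ Craig and B.\ Simon, {\it Subharmonicity of the Lyaponov
index}, Duke Math.\ J.\ {\bf 50}, 551--560 (1983).

\bibitem{Da07} D.\ Damanik, {\it Lyapunov exponents and spectral analysis of
ergodic Schr\"odinger operators: a survey of Kotani theory and its applications},
Proc.\ Sympos.\ Pure Math.\ {\bf 76}, Part 2, 539--563 (2007).

\bibitem{DK05} D.\ Damanik and R.\ Killip, {\it Ergodic potentials with a
discontinuous sampling function are non-deterministic}, Math.\ Res.\ Lett.\
{\bf 12}, 187--192 (2005).

\bibitem{GT94} J.\ S.\ Geronimo and A.\ Teplyaev, {\it A difference equation
arising from the trigonometric moment problem having random reflection
coefficients---an operator theoretic approach}, J.\ Funct.\ Anal.\ {\bf 123},
12--45 (1994).

\bibitem{GZ06} F.\ Gesztesy and M.\ Zinchenko, {\it Weyl--Titchmarsh theory for
CMV operators associated with orthogonal polynomials on the unit circle},
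J.\ Approx.\ Theory {\bf 139}, 172--213 (2006).

\bibitem{GS58} U.\ Grenander and G.\ Szeg\H o, {\it Toeplitz Forms and Their
Applications}, University of California Press, Berkeley, 1958.

\bibitem{KN04} R.\ Killip and I.\ Nenciu, {\it Matrix models for circular
ensembles}, Int.\ Math.\ Res.\ Not.\ {\bf 2004}, no.\ 50, 2665--2701.

\bibitem{KKS85} W.\ Kirsch, S.\ Kotani, and B.\ Simon, {\it Absence of absolutely
continuous spectrum for some one dimensional random but deterministic
Schr\"odinger operators}, Ann.\ Inst.\ H.\ Poincar\'e Phys.\ Th\'eor.\ {\bf 42},
383--406 (1985).

\bibitem{Ko84} S.\ Kotani, {\it Ljapunov indices determine absolutely continuous
spectra of stationary random one-dimensional Schr\"odinger operators}, in
Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, Amsterdam, 1984,
pp.\ 225--247.

\bibitem{Ko89} S.\ Kotani, {\it Jacobi matrices with random potentials taking
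finitely many values}, Rev.\ Math.\ Phys.\ {\bf 1}, 129--133 (1989).

\bibitem{Kr11} H.\ Kr\"uger, {\it Multiscale analysis for ergodic Schr\"odinger
operators and positivity of Lyapunov exponents}, J.\ Anal.\ Math.\ {\bf 115},
343--387 (2011).

\bibitem{Mi86} N.\ Minami, {\it An extension of Kotani's theorem to random
generalized Sturm--Liouville operators}, Comm.\ Math.\ Phys.\ {\bf 103},
387--402 (1986).

\bibitem{PF92} L.\ Pastur and A.\ Figotin, {\it Spectra of Random and
Almost-Periodic Operators}, Springer, Berlin, 1992.

\bibitem{Re11} C.\ Remling, {\it The absolutely continuous spectrum of Jacobi
matrices}, Ann.\ of Math.\ {\bf 174}, 125--171 (2011).

\bibitem{SS15} M.\ Shamis and T.\ Spencer, {\it Bounds on the Lyapunov exponent
via crude estimates on the density of states}, Comm.\ Math.\ Phys.\ {\bf 338},
705--720 (2015).

\bibitem{Si83} B.\ Simon, {\it Kotani theory for one dimensional stochastic Jacobi
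matrices}, Comm.\ Math.\ Phys.\ {\bf 89}, 227--234 (1983).

\bibitem{Si05} B.\ Simon, {\it Orthogonal Polynomials on the Unit Circle, Parts 1
and 2}, Amer.\ Math.\ Soc., Providence, RI, 2005.

\bibitem{Sp22} H.\ Spohn, {\it Hydrodynamic equations for the Ablowitz--Ladik
discretization of the nonlinear Schr\"odinger equation}, J.\ Math.\ Phys.\
{\bf 63}, 033305 (2022).

\bibitem{Te00} G.\ Teschl, {\it Jacobi Operators and Completely Integrable
Nonlinear Lattices}, Amer.\ Math.\ Soc., Providence, RI, 2000.

\bibitem{X26} {\it Spectral theory of one-dimensional Schr\"odinger operators with
Markov, hidden Markov, and unbounded i.i.d.\ potentials}, preprint,
arXiv:2612.35773 (2026).

\end{thebibliography}

\end{document}
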